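\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Fc}{\mathcal{F}^d_{1:p}}
\newcommand{\Tdet}{\mathcal{T}^{\mathrm{det}}_\epsilon}
\newcommand{\Trand}{\mathcal{T}^{\mathrm{rand}}_\epsilon}
\newcommand{\Ts}{T_\star}

\title{Tight Bounds for Finding Stationary Points:\\
First-Order Methods in a Given Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

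\begin{abstract}
We determine, up to numerical constants, how many values and gradients are
needed to find an $\epsilon$-stationary point of a non-convex function on
$\R^d$ whose first $p\le3$ derivatives are Lipschitz. The answer covers all
values of the accuracy, the initial gap and the Lipschitz constants, and all
dimensions above a polylogarithmic threshold. It is the same for deterministic
and randomized methods. For $p=3$ and unit parameters it equals
$\min\{\sqrt d\,\epsilon^{-4/3},\epsilon^{-5/3}\}$. Thus the $\epsilon^{-5/3}$
lower bound holds already in dimension $\epsilon^{-2/3}$, and fails in any
dimension of smaller order. The matching method also removes the logarithm from
the dimension-free upper bound, so the dimension-free complexity is
$\Theta(\epsilon^{-5/3})$ for every $p\ge3$.
\end{abstract}

\section{Introduction}

Let $f:\R^d\to\R$ be smooth and bounded below. We ask how many evaluations of
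$f$ and $\nabla f$ an algorithm must make to reach a point with
\[
  \norm{\nabla f(x)}\le\epsilon .
\]
The answer depends on the number $p$ of derivatives of $f$ that are Lipschitz.
For now, let the initial gap and all Lipschitz constants equal one.

When $d$ is unrestricted, the exponents of $\epsilon$ are known. For $p=1$ the
$\epsilon^{-2}$ rate of gradient descent is optimal~\cite{PartI}. Accelerated
methods attain $\epsilon^{-7/4}$ for $p=2$~\cite{Guilty,LiLin} and
$\epsilon^{-5/3}\log\frac1\epsilon$ for $p\ge3$~\cite{Guilty}. Carmon, Duchi,
Hinder and Sidford~\cite{PartII} proved lower bounds of $\epsilon^{-12/7}$ and
$\epsilon^{-8/5}$ for deterministic methods in these two cases, and
Zhou~\cite{Zhou} raised them to $\epsilon^{-7/4}$ and $\epsilon^{-5/3}$. The
sharp exponents were then extended to randomized methods, for $p=2$
in~\cite{ZhangA,ZSS}, for $p=3$ in~\cite{ZSS}, and for all $p\ge3$
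in~\cite{ZhangB}. For $p=3$ the hard functions have dimension of order
$\epsilon^{-5/3}$ in the deterministic case and $\epsilon^{-14/3}$ in the
randomized case.

In lower dimension a method can estimate the Hessian by finite differences and
reuse it~\cite{Lazy}. For $p=2$ this leads to the rate
$d+d^{1/3}\epsilon^{-3/2}$~\cite{Adil,Chen}, and Wu et al.~\cite{Wu} give
matching lower bounds for the underlying tradeoff between gradient and Hessian
queries, in logarithmic dimension. For $p=3$ the best such rate we know of is
$\tilde O(d\epsilon^{-4/3})$~\cite{Hinder}. Zhang et al.~\cite{ZhangB} leave
three questions open for $p\ge3$: the logarithm in the upper bound, the tradeoff
between dimension and accuracy, and the dependence on the individual Lipschitz
constants. We answer all three for $p=3$, and the first for every $p\ge3$.

\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\toprule
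$p$ & Earlier upper bound & Earlier lower bound & This paper\\
\midrule
1 & $\epsilon^{-2}$ & $\epsilon^{-2}$, large $d$ \cite{PartI}
  & $\Theta(\epsilon^{-2})$\\
2 & $\min\{d^{1/3}\epsilon^{-3/2},\epsilon^{-7/4}\}$ \cite{Adil,Chen,LiLin}
  & $\epsilon^{-7/4}$, large $d$ \cite{ZhangA,ZSS}; \cite{Wu}
  & $\Theta(\min\{d^{1/3}\epsilon^{-3/2},\epsilon^{-7/4}\})$\\
3 & $\tilde O(\min\{d\epsilon^{-4/3},\epsilon^{-5/3}\})$ \cite{Guilty,Hinder}
  & $\epsilon^{-5/3}$, $d\gtrsim\epsilon^{-14/3}$ \cite{ZSS}
  & $\Theta(\min\{d^{1/2}\epsilon^{-4/3},\epsilon^{-5/3}\})$\\
\bottomrule
\end{tabular}
\caption{\label{tab:summary}Query complexity with unit gap and unit Lipschitz
constants. All lower bounds shown apply to randomized methods. The last column
holds for $d\gtrsim\log^2\frac1\epsilon$, and deterministic methods attain it.}
\end{table}

\subsection{Our contributions}

Suppose that $f(0)-\inf f\le\Delta$ and that $\nabla^qf$ is $L_q$-Lipschitz for
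$q\le p$. Define
\begin{equation}\label{eq:Tq}
  T_q=\Delta L_q^{1/q}\epsilon^{-(q+1)/q},\qquad \Ts=\min_{q\le p}T_q ,
\end{equation}
with $T_2=\infty$ if $p=1$. The number $T_q$ is the optimal dimension-free rate
of $q$th-order methods~\cite{PartI}. Our results concern the quantity
\begin{equation}\label{eq:B}
  B=\min\Big\{\sqrt{T_1(1+\Ts)},\;\; d+d^{1/2}\,\Ts,\;\;
  d+(d\,T_2^2\,\Ts)^{1/3}\Big\}.
\end{equation}
For every $p$ and every $d\gtrsim\log^2(2+T_1)$, randomized first-order methods
need $\Omega_p(B)$ queries (Theorem~\ref{thm:lower}). For $p\le3$, a
deterministic method needs only $O(1+B)$ (Theorem~\ref{thm:upper}). Neither
result restricts $\epsilon$, $\Delta$ or the $L_q$.

Table~\ref{tab:summary} lists the cases with unit parameters. We claim no
priority for the rate at $p=2$, which the same proofs cover. At $p=3$ both
bounds are new. When $L_2^2\ll L_1L_3$, formula~\eqref{eq:B} also shows a
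further regime, with optimal rate
$d^{1/3}\Delta L_2^{1/3}L_3^{1/9}\epsilon^{-13/9}$. For $p\ge4$ our two bounds do
not meet; see Section~\ref{sec:further}.

Our hard function makes the algorithm solve about $\Ts$ ill-conditioned linear
systems, one after another. This product structure comes from
Zhou~\cite{Zhou}, and revealing fresh right-hand sides one at a time comes from
Zhang et al.~\cite{ZhangA}. Those constructions spend new coordinates on every
system. We place all systems in the same coordinates, and replace the matrix
before the algorithm has had time to learn it.

\paragraph{Paper organization}
Section~\ref{sec:framework} fixes the model. Section~\ref{sec:convex} treats
convex quadratics, Section~\ref{sec:construction} builds the non-convex
instance, and Section~\ref{sec:lower} proves the lower bound.
Section~\ref{sec:upper} gives the matching method, and
Section~\ref{sec:conclusion} concludes. The longer calculations are in the
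appendix.

\paragraph{Notation}
We write $\norm{\cdot}$ for Euclidean and operator norms, $\norm{\cdot}_F$ for
the Frobenius norm, and $[p]=\{1,\dots,p\}$. We use Banach's
theorem~\cite{Banach} that a symmetric multilinear form on a Euclidean space
attains its operator norm on the diagonal. We identify $\Cx^D$ with $\R^{2D}$
through $\ip xy=\re x^*y$. The letters $c$ and $C$ denote positive numerical
constants that may change from line to line, and $c_p$, $C_p$, $C_j$ may also
depend on their subscript.

\section{The oracle model}\label{sec:framework}

\subsection{Function classes}

\begin{definition}
The class $\Fc=\Fc(\Delta,L_1,\dots,L_p)$ consists of the $C^\infty$ functions
$f:\R^d\to\R$ with $f(0)-\inf f\le\Delta$ and $\norm{\nabla^{q+1}f(x)}\le L_q$
for all $x$ and all $q\in[p]$.
\end{definition}

\noindent
This is the class of~\cite{PartII}, restricted to a single dimension $d$.

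\subsection{Algorithms and complexity measures}

A query at $x$ returns $f(x)$ and $\nabla f(x)$ exactly. A deterministic
algorithm picks each query as a measurable function of the earlier answers. A
randomized algorithm may also use a seed that is independent of $f$. Queries may
lie anywhere, and computation between queries is free.

Let $\Tdet(\mathcal F)$ be the least $t$ for which some deterministic algorithm
has an $\epsilon$-stationary point among its first $t$ queries on every
$f\in\mathcal F$. Define $\Trand(\mathcal F)$ likewise for randomized
algorithms, asking for probability at least $1/2$ on every $f$. Then
$1\le\Trand\le\Tdet$.

\subsection{From a random instance to a lower bound}\label{sec:scaling}

Fix $\epsilon_0=1/100$. We will construct a random function $F$ on which every
algorithm, with probability at least $3/4$, makes $t$ queries without finding an
$\epsilon_0$-stationary point. For $\sigma>0$, put
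\begin{equation}\label{eq:scale}
  f(x)=\frac{\epsilon\sigma}{\epsilon_0}F(x/\sigma),
\end{equation}
and add unused coordinates to reach dimension $d$. The $\epsilon$-stationary
points of $f$ correspond to the $\epsilon_0$-stationary points of $F$. If every
realization of $f$ lies in $\mathcal F$, then averaging gives
$\Trand(\mathcal F)>t$.

\section{Lower bounds for convex quadratics}\label{sec:convex}

Randomized lower bounds for one linear system appear
in~\cite{Simchowitz,Braverman,DEM,Shamir}. We need a system that stays hard
after the algorithm has studied the matrix for a number of queries proportional
to its dimension.

\subsection{A hard linear system}

Let $n\ge2$ be an integer and $\rho=1-1/n$. Let $U$ be a Haar-distributed
unitary matrix on $\Cx^D$, and let $v$ be an independent uniform unit vector.
Define
\[
  A=n^2(I-\rho U)^*(I-\rho U),\qquad\text{so that}\qquad I\preceq A\preceq4n^2I .
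\]
Fix a smooth $\varphi:\R\to[0,1]$ that is $0$ on $(-\infty,-1]$ and $1$ on
$[0,\infty)$. Put $\varphi_j=\varphi(j/n)$ and
\[
  y^\star=\frac1{\sqrt n}\sum_{j\ge-n}\rho^j\varphi_jU^jv,\qquad
  a=\frac1{\sqrt n}\sum_{j\ge0}\rho^jU^jv,\qquad b=Ay^\star .
\]
Let $\tau\ge1$ be an integer constant, chosen in Lemma~\ref{lem:system}. Let
$\hat y$ and $\hat a$ be the sums defining $y^\star$ and $a$, restricted to
$j\le\tau n$. Call $(U,v)$ \emph{good} if $\norm b$, $\norm{\hat y}$ and
$\norm{\hat a}$ are all at most $K$.

\begin{lemma}\label{lem:props}
There is a numerical constant $K\ge1$, independent of $\tau$, for which the
following hold.
\begin{enumerate}[i.]
\item The vector $b$ is a fixed linear combination of $v,U^{-1}v,\dots,U^{-n}v$.
\item The pair $(U,v)$ is good with probability at least $0.98$.
\item If $(U,v)$ is good, then $\norm{\hat y-A^{-1}b}\le2Ke^{-\tau}$.
\end{enumerate}
\end{lemma}

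\begin{proof}
Since $A=n^2[(1+\rho^2)I-\rho U-\rho U^{-1}]$, the coefficient of $U^jv$ in $b$
is
\[
  n^{3/2}\rho^j\big[(\varphi_j-\varphi_{j-1})-\rho^2(\varphi_{j+1}-\varphi_j)\big].
\]
It vanishes unless $-n\le j\le0$. In that range $\rho^j\le4$ and the bracket is
$O(n^{-2})$, so the coefficient is $O(n^{-1/2})$. The law of $U$ is invariant
under $U\mapsto e^{i\theta}U$, and hence
$\E\norm{\sum_j\alpha_jU^jv}^2=\sum_j|\alpha_j|^2$. So $b$, $\hat y$ and
$\hat a$ have bounded second moments, and Markov's inequality gives part~ii.
Finally, $y^\star-\hat y=a-\hat a=(\rho U)^{\tau n+1}a$. On the good event this
gives $\norm a\le K+e^{-\tau}\norm a$, so $\norm a\le2K$, and part~iii follows.
\end{proof}

A \emph{product} is an evaluation of $Uy$ or $U^{-1}y$ at an adaptively chosen
$y$. Two products suffice to compute $Ay$.

\begin{lemma}\label{lem:system}
There are numerical constants $\tau$, $C_0$ and $c_0\le1/2$, with
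$2Ke^{-\tau}\le\epsilon_0$, for which the following holds. Let $1\le k\le c_0n$
and $D\ge C_0(N+n)$. Suppose a randomized procedure computes at most $N$
products, then receives $v$ and computes $U^{-1}v,\dots,U^{-n}v$, then computes
at most $2k$ more products, and outputs $y_1,\dots,y_k$. With probability at
least $0.9$, the pair $(U,v)$ is good and $\norm{y_j-\hat y}>1/10$ for all
$j\in[k]$.
\end{lemma}

The proof is in Appendix~\ref{app:system}. Its idea is that the conditional mean
of $a$ given the products so far has a closed form, and one product raises the
expected squared norm of this mean by only $O(1/n)$. From here on we put
$n_0=\lceil1/c_0\rceil$, and for $n\ge n_0$ we take $k=\lfloor c_0n\rfloor$.

\subsection{Scaling and the resulting bound}

\begin{theorem}\label{thm:convex}
For all $p$, $d$ and all positive parameters,
$\Trand(\Fc)\ge c\min\{d,\sqrt{T_1}\}$. The hard functions are convex
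quadratics.
\end{theorem}

\begin{proof}
Let $n=\lfloor c\min\{d,\sqrt{T_1}\}\rfloor$ for a small $c$. We may assume
$n\ge n_0$, since $\Trand\ge1$. Take $D=\lceil C_0n\rceil\le d/2$ and
$F(y)=\frac12\ip y{Ay}-\ip by$, with $b$ replaced by $0$ if $(U,v)$ is not good.
The gap of $F$ is at most $K^2/2$. With
$\sigma=2\epsilon_0\Delta/(K^2\epsilon)$, the function~\eqref{eq:scale} has gap
at most $\Delta$ and Hessian norm at most $Cn^2\epsilon^2/\Delta\le L_1$. On the
good event, every $\epsilon_0$-stationary point of $F$ is within $2\epsilon_0$
of $\hat y$. Lemma~\ref{lem:system} with $N=0$ shows that the first $k$ queries
miss all such points with probability at least $0.9$.
\end{proof}

\section{A non-convex instance that reuses its coordinates}
\label{sec:construction}

The instance has three parameters: an integer $n\ge n_0$, a number $T=2^H\ge2$
of systems, and a length $S=2^h\ge C'n$. The numerical constant $C'\ge1$ is
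fixed in the proof of Lemma~\ref{lem:gradient}.

We index the systems by the leaves $1,\dots,T$ of a complete binary tree, from
left to right. Leaves have height $0$, and the children of a node $w$ are $w0$
and $w1$. The nodes of height $\min\{h,H\}$ are called \emph{epochs}. Each epoch
has $m=\min\{S,T\}$ leaves. Put
\[
  D=\lceil C_0(\tau+3)mn\rceil,\qquad D'=\lceil4\log(40nT^2)\rceil .
\]
We draw, all independently, a Haar unitary $U_e$ on $\Cx^D$ for each epoch $e$,
a uniform unit vector $v_i\in\Cx^D$ for each leaf $i$, and a uniform unit vector
$u_w\in\R^{D'}$ for each non-root node $w$. We call $u_w$ the \emph{key} of $w$.
The matrix $U_e$ defines $A_e$. For a leaf $i$ in epoch $e$, the pair
$(U_e,v_i)$ defines $(b_i,\hat y_i)$, which we replace by $(0,0)$ if the pair is
not good.

The variable $x$ consists of a block $y\in\Cx^D$ and blocks
$x_{\ell,j}\in\R^{D'}$ for $0\le\ell<H$ and $j\in\{0,1\}$. Its dimension is
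$2D+2HD'$. Height $\ell$ has the length scale
\[
  s_\ell=2^{3\ell/4}+2^{\ell-|\ell-h|/4}.
\]
We use only the following properties of these scales:
\begin{equation}\label{eq:scales}
  s_\ell\ge2^{3\ell/4},\qquad s_{\ell+1}\le3s_\ell,\qquad
  \sum_\ell2^{-\ell}s_\ell\le C,\qquad
  s_\ell\ge2^{3(\ell-h)/4}S\ \text{ for }\ell\ge h .
\end{equation}

Fix smooth non-negative functions $\zeta,\Psi,\Phi,\beta$ on $\R$, and a smooth
function $\psi$, such that:
\begin{itemize}
\item $\zeta$ is non-increasing, is $1$ on $(-\infty,\frac1{16}]$, and is $0$ on
  $[\frac14,\infty)$;
\item $\Psi$ is non-increasing, has $\Psi'\le-5$ on $[0,\frac14]$, and is $0$ on
  $[\frac12,\infty)$;
\item $\Phi$ is non-increasing, has $\Phi'\le-5$ on $[0,4]$, and is $0$ on
  $[5,\infty)$;
\item $\beta'$ has compact support, takes values in $[0,1]$, and is $1$ on
  $[-K(K+1),K(K+1)]$;
\item $\psi$ is non-decreasing, is the identity on $[0,1]$, and is constant on
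  $[2,\infty)$.
\end{itemize}
For a non-root node $w$ of height $\ell$ that is child $j$ of its parent, define
\[
  \xi_w=x_{\ell,j}/s_\ell,\qquad t_w=\norm{\xi_w-u_w}^2,\qquad z_w=\zeta(t_w).
\]
So $z_w$ is a smooth indicator that $x$ holds the key of $w$.

We now define a \emph{progress} $P_w$ and a \emph{flag} $\chi_w$ for each node.
Let $V_0=\sup\beta$, $\bar V_\ell=V_\ell+s_\ell\Phi(0)$ and
$V_{\ell+1}=2\bar V_\ell+s_\ell\Psi(0)$. Set
\begin{align}
  P_i&=\beta(\ip{b_i}y),\qquad \chi_i=\zeta(100\norm{y-\hat y_i}^2)
    &&\text{for a leaf $i$,}\notag\\
  \bar P_w&=P_w+s_\ell\,\chi_w\,\Phi(t_w)
    &&\text{for non-root $w$ of height $\ell$,}\label{eq:P}\\
  P_w&=(1-z_{w0})\bar P_{w0}+z_{w0}(\bar V_\ell+\bar P_{w1})+s_\ell\Psi(t_{w0}),
    \quad\chi_w=z_{w1}
    &&\text{for $w$ of height $\ell+1$.}\notag
\end{align}
By induction, $0\le P_w\le V_\ell$ and $0\le\bar P_w\le\bar V_\ell$ at height
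$\ell$. The quadratic parts are
\begin{align*}
  Q_e&=\tfrac12\ip y{(A_e-I)y}\,\frac{\psi(\norm y^2/S^2)}{\norm y^2/S^2}
    &&\text{for an epoch $e$,}\\
  Q_w&=(1-z_{w0})Q_{w0}+z_{w0}Q_{w1}&&\text{for $w$ above the epochs.}
\end{align*}
Each $Q_e$ is non-negative, non-decreasing along rays, and exactly quadratic on
$\norm y\le S$. With $o$ denoting the root, the unscaled hard instance is
\begin{equation}\label{eq:F}
  F(x)=\frac12\norm y^2+\sum_{\ell,j}\frac{\norm{x_{\ell,j}}^2}{2s_\ell}+Q_o-P_o .
\end{equation}

The construction works like a binary counter. Solving system $i$ raises the flag
$\chi_i$. A raised flag turns on the term $\Phi$, which reveals the key of that
node and pulls $x$ toward it. The key of a left child switches the function over
to the right subtree, and the key of a right child raises the flag of the
parent. The term $\Psi$ prevents a switch from stopping halfway. Each switch
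costs about $s_\ell$ in function value, which is negligible against the $2^\ell$
systems below it. Hiding random directions behind flat regions follows
\cite{WS,PartI}, and hidden paths in low dimension appear in~\cite{Vavasis}.

We need three properties of $F$. The first two hold for every realization and
are proved in Appendices~\ref{app:bounded} and~\ref{app:gradient}.

\begin{lemma}\label{lem:bounded}
The function $F$ is $C^\infty$ and satisfies the following.
\begin{enumerate}[i.]
\item $F(0)-\inf F\le CT$.
\item For every $q\ge1$, $\norm{\nabla^{q+1}F}\le\Lambda_q(1+n^2S^{1-q})$, where
  $\Lambda_q$ depends only on $q$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:gradient}
If $\norm{\nabla F(x)}\le\epsilon_0$, then $z_{o1}=1$ at $x$.
\end{lemma}

\begin{lemma}\label{lem:slow}
For every randomized algorithm run on $F$, with probability at least $3/4$ none
of the first $kT/2$ queries is $\epsilon_0$-stationary.
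\end{lemma}

\begin{proof}
We simulate the algorithm, with one fixed seed, in phases $i=1,\dots,T$. In
phase $i$, call a node \emph{finished} if all its leaves are smaller than $i$.
Obtain $F_i$ from $F$ by three changes. Replace $z_w$ and $\Psi(t_w)$ by $0$ for
every unfinished $w$. Replace $\chi_i$ by $0$. Use for $b_i$ the vector defined
by $(U_e,v_i)$, whether or not this pair is good; here $e$ is the epoch of $i$.

In $F_i$, every subtree to the right of $i$ has weight zero. The flags of $i$
and of its ancestors vanish, so their terms $\Phi$ disappear. Hence $F_i$
involves only the keys of finished nodes, the pairs $(b_j,\hat y_j)$ with $j<i$,
the vector $b_i$, and the matrices of epoch $e$ and of earlier epochs.

The simulator keeps a list of \emph{retained} queries and answers, initially
empty. In phase $i$ it receives $v_i$ and computes $b_i$. It resumes the
algorithm from the retained list for $k$ queries, which it answers according to
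$F_i$. It then computes $U_e^jv_i$ for $j\le\tau n$, which gives $\hat y_i$ and
shows whether $(U_e,v_i)$ is good. The phase \emph{succeeds} if the pair is good
and the $y$-blocks of all $k$ queries are farther than $1/10$ from $\hat y_i$.
The queries of a successful phase are retained, and those of a failed phase are
discarded. The simulator reads all of $U_e$ when epoch $e$ ends.

Each phase uses at most $n+2k+\tau n\le(\tau+3)n$ products with $U_e$.
Lemma~\ref{lem:system}, with $N=(m-1)(\tau+3)n$, shows that each phase fails with
probability at most $1/10$. By Markov's inequality, at least $T/2$ phases succeed
with probability at least $4/5$.

The queries of phase $i$ are independent of the keys that are unfinished in that
phase. The event $t_w\le1/2$ forces $\xi_w\ne0$ and
$\ip{u_w}{\xi_w}\ge\norm{\xi_w}/\sqrt2$. A uniform unit vector in $\R^{D'}$ has
inner product at least $\alpha$ with a fixed unit vector with probability at
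most $e^{-D'\alpha^2/2}$ \cite[Lemma~2.2]{Ball}. There are at most $nT$ simulated
queries and $2T$ keys. So, except with probability $2nT^2e^{-D'/4}\le1/20$, every
simulated query has $t_w>1/2$ for all $w$ unfinished in its phase.

On this event, $F_i=F$ near each query retained in phase $i$. By induction, the
retained queries are the first queries of the true run on $F$. The node $o1$ is
unfinished in every phase, so $z_{o1}=0$ at all of them. By
Lemma~\ref{lem:gradient}, none is $\epsilon_0$-stationary.
\end{proof}

\section{Lower bounds for randomized first-order methods}\label{sec:lower}

\begin{theorem}\label{thm:lower}
There is a numerical constant $C$, and for each $p\ge1$ a constant $c_p>0$, such
that the following holds. Let $\Delta,L_1,\dots,L_p,\epsilon$ be positive, let
$B$ be as in~\eqref{eq:B}, and let $d\ge C\log^2(2+T_1)$. Then
\[
  \Trand(\Fc)\ge c_pB .
\]
\end{theorem}

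Before the proof we explain the exponents and comment on the hypothesis.

\paragraph{Where the exponents come from}
The instance forces about $n\Ts$ queries and needs dimension about $nS$. By
Lemma~\ref{lem:bounded}, changing the matrix over a length $S$ costs $n^2/S$ in
the third derivative and $n^2/S^2$ in the fourth. A binding constraint on the
third derivative therefore requires $S\approx n^2$, and allows
$n\approx d^{1/3}$. A binding constraint on the fourth requires only
$S\approx n$, and allows $n\approx d^{1/2}$.

\paragraph{The condition on the dimension}
Some such condition is necessary. For $d=1$, a number of queries logarithmic in
$1/\epsilon$ suffices~\cite{CBS}.

\subsection{Proof of Theorem~\ref{thm:lower}}

If $\Ts$ is below a constant $C_p$, then
$B\le(1+C_p)\min\{\sqrt{T_1},d\}$ and Theorem~\ref{thm:convex} applies. So
assume that $\Ts$ is large in terms of $p$. Put
\[
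  \kappa=\frac{T_1}{\Ts},\qquad \eta=\Big(\frac{T_2}{\Ts}\Big)^2,\qquad
  \nu=\min\Big\{\sqrt\kappa,\ \max\big\{d/\Ts,\ \min\{d^{1/2},(\eta d)^{1/3}\}\big\}\Big\}.
\]
All three numbers are at least $1$, and $\nu\Ts\ge B/2$. Let
$n=\max\{n_0,\lfloor c\nu\rfloor\}$ for a small numerical $c$. Let $S$ be the
least power of two with $S\ge C'\max\{n,n^2/\eta\}$. Define $f$
by~\eqref{eq:scale}, with $\sigma=\Gamma\Delta/(\epsilon\Ts)$ for a large
constant $\Gamma$ depending on $p$.

\paragraph{Membership in the class}
By~\eqref{eq:Tq}, $L_q\sigma^q=\epsilon(\Gamma T_q/\Ts)^q$.
Lemma~\ref{lem:bounded} therefore gives $\norm{\nabla^{q+1}f}\le L_q$ provided
that
\[
  \Lambda_q(1+n^2S^{1-q})\le\epsilon_0(\Gamma T_q/\Ts)^q .
\]
This holds for all $q\in[p]$ once $\Gamma$ is large. Indeed
$n^2\le n_0^2\kappa$ handles $q=1$, $n^2/S\le\eta$ handles $q=2$, and $n\le S$
handles $q\ge3$. The gap of $f$ is at most $C\Gamma\Delta T/\Ts$. We let $T$ be
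the largest power of two for which this is at most $\Delta$. Then
$c_p\Ts\le T\le\Ts$, and $T\ge2$ because $\Ts$ is large.

\paragraph{The dimension}
We have $2D\le Cn\min\{S,T\}$. If $n=n_0$, this is a numerical constant.
Otherwise $n\le c\nu$, and there are two cases. If $\nu\le d/\Ts$, then
$nT\le cd$. If $\nu\le\min\{d^{1/2},(\eta d)^{1/3}\}$, then
$nS\le2C'\max\{n^2,n^3/\eta\}\le2C'c^2d$. So $2D\le d/2$ in all cases. Since
$T\le T_1$ and $n\le n_0+\sqrt{T_1}$, the hypothesis on $d$ also gives
$2HD'\le d/2$.

Thus every realization of $f$ lies in $\Fc$. Lemma~\ref{lem:slow} now gives
$\Trand(\Fc)\ge kT/2\ge c_p\nu\Ts\ge c_pB/2$. \qed

\section{Tightness of Theorem~\ref{thm:lower}}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $p\le3$. For every $d$, $\Tdet(\Fc)\le C(1+\sqrt{T_1(1+\Ts)})$. If
$d\ge\log(2+T_1)$, then
\[
  \Tdet(\Fc)\le C(1+B).
\]
\end{theorem}

The method follows the ``convex until proven guilty'' principle of~\cite{Guilty}
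and preconditions with an old Hessian, as in~\cite{Adil}. It runs an accelerated
method as though $f$ were well behaved. It then inspects the few low-dimensional
subspaces on which the analysis depends. Each inspection either validates the
analysis or finds a point of lower value.

\subsection{Searching a subspace}

\begin{lemma}\label{lem:search}
Let $\phi$ be a smooth function on a Euclidean space of dimension at most $5$,
with $\phi(0)=0$ and $1$-Lipschitz $q$th derivative, where $q\in\{2,3\}$.
\begin{enumerate}[i.]
\item For $\varrho,\alpha>0$, one can minimize $\phi$ over the ball
  $\norm h\le\varrho$ to within $\alpha\varrho^{q+1}$, using a number of function
  values that depends only on $\alpha$.
\item If $q=3$ and $\phi\ge-\gamma$ on the segment $[-h,h]$, then
  \[
    |\nabla^3\phi(0)[h,h,h]|\le24\gamma+12\,|\nabla^2\phi(0)[h,h]|+\norm h^4 .
  \]
\end{enumerate}
\end{lemma}

\begin{proof}
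For part~i, cover the ball by cubes of side $s\varrho$. On each cube,
interpolate $\phi$ on a regular grid by a polynomial of degree $q$ in each
variable. Interpolation reproduces the Taylor polynomial of degree $q$, so its
error is at most $C(s\varrho)^{q+1}$. Take $s$ small in terms of $\alpha$ and
minimize the interpolants over the ball.

For part~ii, let $g(t)=t\ip{\nabla\phi(0)}h+\frac{t^3}6\nabla^3\phi(0)[h,h,h]$.
Taylor's theorem at $\pm th$ gives
$|g(t)|\le\gamma+\frac12|\nabla^2\phi(0)[h,h]|+\frac1{24}\norm h^4$ for
$t\in[0,1]$. Now use $\nabla^3\phi(0)[h,h,h]=8(g(1)-2g(\frac12))$.
\end{proof}

Part~ii is a non-convex relative of Nesterov's bound on the third derivative of
a convex function~\cite{Nesterov}. See~\cite{HeZhang} for second-order methods
that exploit third-order smoothness.

\subsection{One accelerated round}

Let $\phi(0)=0$ and $\hat\phi(h)=\phi(h)+\norm h^2$. Given $L\ge1$, put
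$k=\lceil\sqrt L\rceil$, $\theta_k=1$ and
$\theta_t=(\theta_{t+1}^2+\theta_{t+1}+1)^{1/2}$ for $t<k$. Let $\beta_0=0$ and
$\beta_t=\theta_t/(1+\theta_{t-1})\in(0,1)$ for $t\ge1$. Starting from
$x_{-1}=x_0=0$, iterate
\begin{equation}\label{eq:agd}
  y_t=x_t+\beta_t(x_t-x_{t-1}),\qquad x_{t+1}=y_t-\nabla\hat\phi(y_t)/L,
  \qquad t=0,\dots,k .
\end{equation}
This is a version of FISTA-G~\cite{LPR}, which builds on OGM-G~\cite{KF}. Define
$\mathcal V_t=\spn\{x_{t-1},x_t,x_{t+1},x_{k+1}\}$ and $\delta=10^{-8}$.

\begin{lemma}\label{lem:round}
Let $\phi$ be smooth, with $1$-Lipschitz second or third derivative. Suppose
that for each $t=0,\dots,k$,
\begin{enumerate}[(a)]
\item $\phi\ge-\delta$ on the unit ball of $\mathcal V_t$, and
\item $\nabla^2\hat\phi(0)[h,h]\le\frac L3\norm h^2$ for all $h\in\mathcal V_t$.
\end{enumerate}
Then $\norm{y_k}\le1$ and $\norm{\nabla\phi(y_k)}\le1/100$.
\end{lemma}

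We prove the lemma in Appendix~\ref{app:round}. A \emph{round} for a function
$g$ at a point $w$ runs~\eqref{eq:agd} on $\phi(h)=g(w+h)-g(w)$. It then
minimizes $\phi$ over the unit ball of each $\mathcal V_t$ to within $\delta/2$.
If it finds $h$ with $\phi(h)\le-\delta/2$, the round \emph{moves} to $w+h$.
Otherwise condition~(a) holds. A round costs $O(\sqrt L)$ queries.

\subsection{Proof of Theorem~\ref{thm:upper}}

Gradient descent needs $O(1+T_1)$ queries, which settles the cases $T_1\le1$ and
$\Ts=T_1$. In the remaining case, increase each $L_q$ with $T_q<1$ until
$T_q=1$. This enlarges the class and increases both claimed bounds by at most a
constant factor. So we may assume $\Ts\ge1$. Rescale $f$ and $x$ so that
$\epsilon=1$ and $\Delta=\Ts$. Then $L_q=(T_q/\Ts)^q$. With $\kappa$ and $\eta$
as in Section~\ref{sec:lower}, we have $L_1=\kappa\le T_1$ and $L_2=\eta$, and one
of $L_2,L_3$ equals $1$.

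\paragraph{The dimension-free bound}
Run rounds for $f$ from $0$, with $L=3(\kappa+2)$. Condition~(b) always holds.
At most $2\Ts/\delta$ rounds move, and the first round that does not move yields
a $1$-stationary point. The cost is $O(\sqrt\kappa\,\Ts)=O(\sqrt{T_1\Ts})$.

\paragraph{Preconditioning}
It remains to achieve $O(d+\Ts\min\{d^{1/2},(\eta d)^{1/3}\})$. Choose
\[
  (R,\mu)=\begin{cases}
    \big(3(d^2/\eta)^{1/3},\ 4\eta R\big)&\text{if }\eta\le\sqrt d,\\
    \big(3\sqrt d,\ (200R)^2\big)&\text{if }\eta>\sqrt d .
  \end{cases}
\]
In both cases $R\ge3$, $R\sqrt\mu=O(d)$ and
$3d/R=\min\{d^{1/2},(\eta d)^{1/3}\}$. In the second case $L_3=1$.

The method works in stages, each with an anchor $\bar x$. The first anchor is
$0$. A stage begins by computing a symmetric $\hat H$ with
$\norm{\hat H-\nabla^2f(\bar x)}\le1$, from $d+1$ gradients and finite
differences. Put
\[
  M=(I+|\hat H|/\mu)^{-1/2},\qquad g(w)=f(\bar x+Mw),\qquad \tilde H=M\hat HM .
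\]
Since $\norm M\le1$, the function $g$ obeys the same derivative bounds as $f$.
Also $\norm{\tilde H}\le\mu$ and $\norm{\nabla^2g(0)-\tilde H}\le1$. Call a
subspace $\mathcal V$ \emph{regular} if
\[
  |(\nabla^2g(w)-\tilde H)[h,h]|\le\tfrac\mu2\norm h^2
  \qquad\text{for all }w,h\in\mathcal V\text{ with }\norm w\le R .
\]

If $\eta\le\sqrt d$, every subspace is regular, because $1+\eta R\le\mu/2$. If
$\eta>\sqrt d$, we \emph{test} a subspace of dimension at most $5$ by minimizing
$g$ over its ball of radius $\sqrt\mu$ to within $\mu^2/2$. This takes $O(1)$
queries. If the test finds $w$ with $g(w)\le g(0)-\mu^2/2$, the stage ends and
$\bar x+Mw$ is the next anchor. Otherwise $g\ge g(0)-\mu^2$ on that ball.
Lemma~\ref{lem:search}.ii then bounds the norm of $\nabla^3g(0)$ on the subspace
by $49\sqrt\mu$. The subspace is therefore regular, since
$1+49\sqrt\mu R+R^2/2\le\mu/2$.

The stage runs up to $\lfloor R\rfloor-1$ rounds for $g$ from $w=0$, with
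$L=3(\frac32\mu+2)$. If all of them move, then $g$ has dropped by at least
$\delta R/6$, and the stage ends with the corresponding new anchor. Suppose
instead that the round at $w$ does not move. Then $\norm w\le R-2$, and we test
the subspaces $\mathcal V_t+\spn\{w\}$. Unless this ends the stage, they are
regular and condition~(b) holds. Lemma~\ref{lem:round} then gives a point $w_0$
with $\norm{w_0}\le R-1$ and $\norm{\nabla g(w_0)}\le1/100$.

\paragraph{Undoing the preconditioner}
We still need a small gradient of $f$. Let $\Sigma=\operatorname{sign}(\hat H)$,
with $\operatorname{sign}(0)=1$. Then $\Sigma$ is a symmetric orthogonal matrix
that commutes with $M$, and $\tilde H+\mu\Sigma M^2=\mu\Sigma$. Define
\[
  E(w)=\nabla g(w)+\mu\Sigma M^2(w-w_0),\qquad w_{j+1}=w_j-\Sigma E(w_j)/\mu .
\]
The identity for $\Sigma$ gives
\[
  E(w_{j+1})=\int_0^1\big(\nabla^2g(w_j+s(w_{j+1}-w_j))-\tilde H\big)
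  (w_{j+1}-w_j)\,ds .
\]
After each step we test $\spn\{w_j,w_{j+1},E(w_{j+1})\}$. As long as the stage
does not end, induction gives $\norm{E(w_j)}\le2^{-j}/100$ and
$\norm{w_j-w_0}\le1/(50\mu)$, so the iterates stay in the ball of radius $R$.
Since $\norm{M^{-1}}^2\le2+\kappa$,
\[
  \norm{\nabla f(\bar x+Mw_j)}
  =\norm{M^{-1}E(w_j)-\mu\Sigma M(w_j-w_0)}
  \le\frac{2^{-j}\sqrt{2+\kappa}}{100}+\frac1{50}.
\]
This is at most $1$ for $j=\lceil\log_2(2+\kappa)\rceil$, and the method stops
there.

A stage costs $O(d+R\sqrt\mu+\log(2+\kappa))=O(d)$ queries. Every stage but the
last lowers the value at the anchor by at least $\delta R/6$. The total cost is
$O(d+d\,\Ts/R)$, as required. \qed

\section{Concluding remarks}\label{sec:conclusion}

\subsection{What the bounds show}

\paragraph{Randomization}
For $p\le3$ and $d\gtrsim\log^2(2+T_1)$, the deterministic and randomized
complexities are both of order $1+B$. Randomization saves at most a constant
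factor.

\paragraph{When the dimension stops mattering}
With unit parameters, the dimension-free rate sets in at
$d\asymp\epsilon^{-3/4}$ for $p=2$ and at $d\asymp\epsilon^{-2/3}$ for $p=3$.
For $p=1$, gradient descent is optimal already at $d\asymp\log^2\frac1\epsilon$.

\paragraph{The dimension-free rate for $p\ge3$}
Theorem~\ref{thm:upper} applies to any function with at least three Lipschitz
derivatives. Together with the lower bounds of~\cite{Zhou,ZhangB}, it shows that
the dimension-free complexity is $\Theta_p(\epsilon^{-5/3})$ for every $p\ge3$.

\subsection{Open questions}\label{sec:further}

\paragraph{Smoothness beyond the third order}
We have not determined the dependence on $d$ for $p\ge4$. With unit parameters,
Theorem~\ref{thm:lower} gives
$\min\{\sqrt d\,\epsilon^{-(p+1)/p},\epsilon^{-3/2-1/(2p)}\}$. This yields the
bound of~\cite{ZSS} in dimension $\epsilon^{-(p-1)/p}$ rather than
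$\epsilon^{-4-2/p}$. In very high dimension it is weaker than the
$\epsilon^{-5/3}$ of~\cite{Zhou,ZhangB}, because our flat regions have large
derivatives of high order. Does $\epsilon^{-5/3}$ remain a lower bound in
dimension $\epsilon^{-2/3}$ for all $p$? By Theorem~\ref{thm:upper}, no dimension
of smaller order can work.

\paragraph{Very low dimension}
The threshold $\log^2(2+T_1)$ arises from logarithmically many heights, each with
keys of logarithmic length. We have not shown that it is optimal.

\appendix

\section{Deferred proofs}

\subsection{Proof of Lemma~\ref{lem:system}}\label{app:system}

After the procedure stops, we compute $\tau n$ further products to obtain
$Uv,\dots,U^{\tau n}v$. Put $t_1=N+n+2k$ and $t_2=t_1+\tau n$. Taking $C_0$ large
in terms of $\tau$ ensures $t_2\le D/2$. After $t$ products, $U$ is known on a
subspace $\mathcal D_t$. We may assume that each forward product is applied to a
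unit vector orthogonal to $\mathcal D_t$, and each backward product to a unit
vector orthogonal to $U\mathcal D_t$. We replace a redundant or omitted product
by a new one of the same type, so that $\dim\mathcal D_t=t$. Let $\mathcal H_t$
be the history at time $t$. It includes the private randomness, and it includes
$v$ for $t\ge N$.

\paragraph{The conditional mean}
Let $\Pi_t$ and $\Pi_t'$ be the orthogonal projections onto $\mathcal D_t^\perp$
and $(U\mathcal D_t)^\perp$. Put
\[
  W_t=U(I-\Pi_t),\qquad G_t=(I-\rho W_t)^{-1},\qquad G=(I-\rho U)^{-1}.
\]
By invariance of Haar measure and induction on $t$, conditionally on
$\mathcal H_t$ the map $U-W_t$ is a Haar-distributed isometry from
$\mathcal D_t^\perp$ onto $(U\mathcal D_t)^\perp$. Its law is unchanged by a
phase. The function $z\mapsto(I-\rho W_t-\rho z(U-W_t))^{-1}$ is analytic near
the closed unit disc, so the mean value property gives
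$\E[G\mid\mathcal H_t]=G_t$. Hence, for $t\ge N$,
\[
  M_t=G_tv,\qquad X_t=2\re v^*G_tv-1,\qquad Y_t=\tr G_t-D
\]
are the conditional expectations of $M=Gv=\sqrt n\,a$, $X=2\re v^*Gv-1$ and
$Y=\tr G-D$.

We use the formula $\E|\tr U^j|^2=\min\{j,D\}$ for $j\ge1$~\cite{DE}. It gives
$\E|v^*U^jv|^2=(\min\{j,D\}+D)/(D(D+1))\le2/D$. Distinct powers of $U$ are
uncorrelated by phase invariance. Expanding $G=\sum_{j\ge0}\rho^jU^j$ therefore
yields
\begin{equation}\label{eq:moments}
  \E X=1,\qquad \operatorname{Var}X\le4n/D,\qquad \E Y=0,\qquad \E|Y|^2\le n^2 .
\end{equation}
By Jensen's inequality, the same bounds hold for $X_t$ and $Y_t$.

\paragraph{Deterministic estimates}
Since $W_t^*W_t=I-\Pi_t$ and $W_tW_t^*=I-\Pi_t'$,
\begin{equation}\label{eq:poisson}
  G_t+G_t^*-I=G_t^*\big[(1-\rho^2)I+\rho^2\Pi_t\big]G_t
  =G_t\big[(1-\rho^2)I+\rho^2\Pi_t'\big]G_t^* .
\end{equation}
Each bracket dominates both its projection and $I/n$. Also
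$\Pi_t'G_t=\Pi_t'$, so $r^*G_tr=1$ for a unit vector $r\perp U\mathcal D_t$. For
such $r$, the first identity gives
\begin{equation}\label{eq:det}
  \norm{\Pi_tM_t}^2\le X_t,\qquad \norm{\Pi_tG_tr}\le1,\qquad \norm{G_tr}^2\le n .
\end{equation}
The trace of the second identity gives
$\norm{G_t\Pi_t'}_F^2\le D+2\re Y_t$. The matrix $G_t\Pi_t'$ is the sum of
$\Pi_t'$ and $(I-\Pi_t')G_t\Pi_t'$, which are orthogonal. So
$\norm{G_t\Pi_t'}_F^2\ge D-t$, and the second summand has squared Frobenius norm
at most $t+2|Y_t|$. Thus every orthogonal projection $Z$ satisfies
\begin{equation}\label{eq:frob}
  \norm{ZG_t\Pi_t'}_F^2\le2\operatorname{rank}Z+2t+4|Y_t| .
\end{equation}
The same trace gives
$(1-\rho^2)\norm{G_t}_F^2\le D+2\re Y_t-\rho^2(D-t)$. Since $v$ is independent
of $G_N$, it follows that
\begin{equation}\label{eq:start}
  \E\norm{M_N}^2=\E\norm{G_N}_F^2/D\le1+nN/D .
\end{equation}

\paragraph{The effect of one product}
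A product gives $W_{t+1}=W_t+rq^*$, with unit vectors $q\perp\mathcal D_t$ and
$r\perp U\mathcal D_t$. In a forward product, $q$ is chosen and $r$ is
conditionally uniform. In a backward product the roles are exchanged. By the
Sherman--Morrison formula,
\[
  M_{t+1}-M_t=\frac{\rho\,q^*M_t}{1-\rho\,q^*G_tr}\,G_tr .
\]
By~\eqref{eq:det}, $q^*G_tr$ is the inner product of the uniform vector with a
fixed vector of norm at most $1$. So $|q^*G_tr|\le1$, and $|q^*G_tr|>1/2$ has
conditional probability at most $(3/4)^{D-t-1}$. On this rare event,
$\norm{M_{t+1}-M_t}^2\le n^3X_t$. Its contribution to the conditional second
moment is at most $n^3(3/4)^{D/2-1}X_t\le CX_t/D$. Off this event the denominator
has modulus at least $1/2$. For an $\mathcal H_t$-measurable projection $Z$, we
obtain
\[
  \E\big[\norm{Z(M_{t+1}-M_t)}^2\mid\mathcal H_t\big]\le\frac{CX_t}D\cdot
  \begin{cases}
    1+\norm{ZG_t\Pi_t'}_F^2&\text{for a forward product,}\\
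    n&\text{for a backward product.}
  \end{cases}
\]
By~\eqref{eq:moments}, $\E X_t=1$ and $\E[X_t|Y_t|]\le Cn$. Together
with~\eqref{eq:frob}, this bounds $\E\norm{Z(M_{t+1}-M_t)}^2$ by $C$ for any
product, by $Cn/D$ for a backward product, and by $Ct/D$ when
$\operatorname{rank}Z\le t$ and $n\le t$.

\paragraph{Conclusion}
Martingale increments are orthogonal. Starting from~\eqref{eq:start}, and adding
the $n$ backward products and the $2k$ arbitrary ones, we get
\[
  \E\norm{M_{t_1}}^2\le1+nN/D+Cn^2/D+Ck .
\]
Let $Z$ project onto the complex span of $y_1,\dots,y_k$ and
$U^{-1}v,\dots,U^{-n}v$. It is $\mathcal H_{t_1}$-measurable and has rank at most
$t_1$, so
\[
  \E\norm{Z(M_{t_2}-M_{t_1})}^2\le C\tau n\,t_2/D .
\]
The vector $\sqrt n\,\hat a$ is known at time $t_2$, and a conditional mean
minimizes the mean squared error. Hence
\[
  \E\norm{M-M_{t_2}}^2\le n\,\E\norm{a-\hat a}^2\le ne^{-2\tau}.
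\]
Combining the three estimates,
\[
  \E\norm{Za}^2\le C\Big(e^{-2\tau}+\frac kn+\frac{\tau^2(N+n)}D\Big).
\]
We choose $\tau$ large, and then $c_0$ small and $C_0$ large, so that this is at
most $1/250$. Then $\norm{Za}\le1/4$ except with probability $0.07$.

Identity~\eqref{eq:poisson}, with $U$ in place of $W_t$, gives
$\norm a^2=X/(1+\rho)\ge X/2$. By~\eqref{eq:moments} and Chebyshev's inequality,
$\norm a\ge1/2$ except with probability $16n/D\le0.01$. So, with probability at
least $0.9$, the pair is good and $\norm{(I-Z)a}\ge1/4$. The vectors $y_j$ and
$y^\star-a$ lie in the range of $Z$. Therefore $\norm{y_j-y^\star}\ge1/4$ and
$\norm{y_j-\hat y}\ge1/4-\epsilon_0>1/10$. \qed

\subsection{Proof of Lemma~\ref{lem:bounded}}\label{app:bounded}

We have $2^{-\ell-1}V_{\ell+1}\le2^{-\ell}V_\ell+C2^{-\ell}s_\ell$, so
$V_\ell\le C2^\ell$ by~\eqref{eq:scales}. Part~i follows from $F(0)\le0$ and
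$F\ge-V_H$.

For part~ii we differentiate along lines. For non-root $w$ of height $\ell$, the
$j$th derivatives of $z_w$, $\Psi(t_w)$, $\Phi(t_w)$ and $\chi_w$ are at most
$C_js_\ell^{-j}$. For $\chi_w$ this uses $s_\ell\le3s_{\ell-1}$ and $s_0\le2$. Let
$m_0(\ell)=V_\ell$. For $j\ge1$, let $m_j(\ell)$ be the supremum of
$\norm{\nabla^jP_w}$ over nodes of height $\ell$, so that $m_j(0)\le C_j$. Apply
Leibniz's rule to~\eqref{eq:P}. The terms in which $z_{w0}$ is not
differentiated form a convex combination, so
\[
  m_j(\ell+1)\le m_j(\ell)
  +C_j\Big(s_\ell^{1-j}+\sum_{i=1}^js_\ell^{-i}\,m_{j-i}(\ell)\Big).
\]
For $j=1$ the increment is at most $C2^{\ell/4}$, which gives
$m_1(\ell)\le C2^{\ell/4}$. For $j\ge2$, induction on $j$ bounds the increment by
$C_j2^{-\ell/2}$, which gives $m_j(\ell)\le C_j$.

The function $Q_e(Sy)/(nS)^2$ is homogeneous of degree $0$ for $\norm y^2\ge2$,
and $\norm{A_e-I}\le4n^2$. Hence $\norm{\nabla^jQ_e}\le C_jn^2S^{2-j}$ for all
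$j\ge0$. Let $r_j(\ell)$ be the supremum of $\norm{\nabla^jQ_w}$ at height
$\ell\ge h$. As above,
\[
  r_j(\ell+1)\le r_j(\ell)+C_j\sum_{i=1}^js_\ell^{-i}\,r_{j-i}(\ell).
\]
Since $\sum_{\ell\ge h}(S/s_\ell)^i\le C$ for $i\ge1$, induction on $j$ gives
$r_j(\ell)\le C_jn^2S^{2-j}$. The remaining terms of~\eqref{eq:F} form a
quadratic whose Hessian has norm at most $1$. \qed

\subsection{Proof of Lemma~\ref{lem:gradient}}\label{app:gradient}

Fix $x$ with $\norm{\nabla F(x)}\le\epsilon_0$. We bound $y$, show that the
switches select a single leaf, and then climb from that leaf to the root.

\paragraph{Step 1: bounding $y$}
Unrolling the recursions shows that $Q_o$ is a convex combination of the $Q_e$.
It also shows that $P_o$ is a convex combination $\sum_i\pi_i\bar P_i$ plus terms
that do not involve $y$. None of the weights involves $y$. So
\begin{equation}\label{eq:grady}
  \nabla_yF=y+\nabla_yQ_o
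  +\sum_i\pi_i\big[\lambda_i(y-\hat y_i)-\beta'(\ip{b_i}y)\,b_i\big],
\end{equation}
where $\lambda_i=-200s_0\zeta'(100\norm{y-\hat y_i}^2)\Phi(t_i)\in[0,C]$. If some
$\lambda_i$ is positive, then $\norm{y-\hat y_i}\le1/20$. Otherwise, take the
inner product of~\eqref{eq:grady} with $y$ and use $\ip y{\nabla_yQ_o}\ge0$ to
get $\norm y\le K+\epsilon_0$. In both cases $\norm y\le K+1$, which is less than
$S$ for large $C'$. The same inner product now gives
$2Q_o=\ip y{\nabla_yQ_o}\le C$. Moreover every $Q_w$ is at most $Cn^2$ at $x$.
These constants do not depend on $C'$.

\paragraph{Step 2: no switch is half open}
For a non-root node $w$, let $\nabla_wF$ be the gradient in the block that
defines $\xi_w$. Suppose that
\begin{equation}\label{eq:radial}
  \nabla_wF=\xi_w+\lambda(\xi_w-u_w)\qquad\text{with }\lambda\ge0 .
\end{equation}
Solving for $\xi_w$ gives $\norm{\xi_w}\le1$ and
$\norm{\xi_w-u_w}\le(1+\epsilon_0)/(1+\lambda)$. So $t_w\le4$ always, and
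$t_w<1/16$ if $\lambda\ge8$.

Call the root \emph{active}. If $w$ is active, call $w0$ active when
$t_{w0}>1/4$, and call $w1$ active when $t_{w0}<1/16$. Near $x$, an active node
has weight one in the recursions, and all other nodes of its height have weight
zero. Let $w$ be active, of height $\ell+1$. Differentiating~\eqref{eq:P} gives
$\nabla_{w0}F=\xi_{w0}+\lambda(\xi_{w0}-u_{w0})$, where
\begin{equation}\label{eq:lambda}
  \frac\lambda2=-\Psi'(t_{w0})-(1-z_{w0})\chi_{w0}\Phi'(t_{w0})
  +\frac{|\zeta'(t_{w0})|}{s_\ell}
  \big(\bar V_\ell+\bar P_{w1}-\bar P_{w0}+Q_{w0}-Q_{w1}\big).
\end{equation}
The terms $Q_{w0}$ and $Q_{w1}$ are present only if $w$ lies above the epochs.
Since $\bar P_{w0}\le\bar V_\ell$, only $-Q_{w1}$ can contribute negatively. When
it is present, we have $s_\ell\ge S$ and $z_{w0}Q_{w1}\le Q_w=Q_o\le C$. Because
$\zeta$ is non-negative with bounded second derivative,
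$|\zeta'|\le C\sqrt\zeta$. Thus
\[
  \frac{|\zeta'(t_{w0})|\,Q_{w1}}{s_\ell}
  \le\frac{C\sqrt{z_{w0}Q_{w1}}\,\sqrt{Q_{w1}}}S\le\frac{Cn}S\le1,
\]
where the last step fixes $C'$. If $t_{w0}\in[1/16,1/4]$, then
$\lambda\ge2(5-1)=8$, which forces $t_{w0}<1/16$. This is a contradiction. So
every active internal node has an active child, and there is an active leaf $i$.
Let $e$ be its epoch.

\paragraph{Step 3: the active leaf is solved}
Since $\norm y\le K+1$, we have $\beta'(\ip{b_i}y)=1$, and~\eqref{eq:grady} reads
$\nabla_yF=A_ey-b_i+\lambda_i(y-\hat y_i)$. Equivalently,
\[
  (A_e+\lambda_iI)(y-\hat y_i)=\nabla_yF+A_e(A_e^{-1}b_i-\hat y_i).
\]
Now $A_e\succeq I$ and $\norm{A_e^{-1}b_i-\hat y_i}\le\epsilon_0$. Hence
$\norm{y-\hat y_i}\le2\epsilon_0$, and $\chi_i=1$.

\paragraph{Step 4: climbing to the root}
Let $w$ be an active non-root node with $\chi_w=1$. We claim
that~\eqref{eq:radial} holds with $\lambda\ge-2\Phi'(t_w)$. If $w$ is a left
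child, this follows from~\eqref{eq:lambda}, because $z_w=\zeta'(t_w)=0$. If $w$
is a right child, its block enters $P_o$ only through the term
$s_\ell\chi_w\Phi(t_w)$ and through the flag of its parent. The contribution of
that flag is non-increasing in $t_w$, so the claim holds again.

It follows that $t_w\le4$, hence $\lambda\ge10$, hence $t_w<1/16$. An active left
child has $t_w>1/4$, so $w$ is a right child, and the flag of its parent is
$z_w=1$. Induction from the active leaf gives $z_{o1}=1$. \qed

\subsection{Proof of Lemma~\ref{lem:round}}\label{app:round}

\paragraph{Local convexity}
Fix $t$ and work inside $\mathcal V_t$. Let $N(h)^2=\nabla^2\hat\phi(0)[h,h]$. For
a unit vector $h$, Taylor's theorem and~(a) give
\[
  -2\delta\le\phi(h)+\phi(-h)\le\nabla^2\phi(0)[h,h]+\tfrac13 .
\]
So $N$ is a Euclidean norm on $\mathcal V_t$, with $\norm h\le N(h)$ and
$|\nabla^2\phi(0)[h,h]|\le N(h)^2$. We claim that on the ellipsoid
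$\mathcal E_t=\{h\in\mathcal V_t:N(h)\le1/50\}$,
\begin{equation}\label{eq:sandwich}
  \tfrac12N(v)^2\le\nabla^2\hat\phi(h)[v,v]\le\tfrac32N(v)^2
  \qquad\text{for all }v\in\mathcal V_t .
\end{equation}
This is immediate if the Hessian is $1$-Lipschitz. If the third derivative is
$1$-Lipschitz, Lemma~\ref{lem:search}.ii gives $|\nabla^3\phi(0)[h,h,h]|\le14$
when $N(h)=1$. By Banach's theorem,
$|\nabla^3\phi(0)[h,v,v]|\le14N(h)N(v)^2$. The Taylor remainder of the Hessian
adds at most $\frac12\norm h^2\norm v^2$, and~\eqref{eq:sandwich} follows.

If $N(h)=\sqrt\delta$, then
$-\delta\le\hat\phi(\pm h)\le\pm\ip{\nabla\phi(0)}h+\frac34\delta$. By
homogeneity, $|\ip{\nabla\phi(0)}h|\le2\sqrt\delta\,N(h)$ on $\mathcal V_t$.
Together with~\eqref{eq:sandwich}, this shows that
\begin{equation}\label{eq:sublevel}
  h\in\mathcal E_t\ \text{ and }\ \hat\phi(h)\le0
  \qquad\text{imply}\qquad N(h)\le8\sqrt\delta .
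\end{equation}

\paragraph{The iterates stay in the ellipsoids}
Write $g_t=\nabla\hat\phi(y_t)$ and $u_t=x_{t+1}-x_t$. Both vectors lie in
$\mathcal V_t$. We show by induction that $N(x_t)\le8\sqrt\delta$ and
$\hat\phi(x_t)+\frac L2\norm{u_{t-1}}^2\le0$. Assume this up to time $t$. Then
$N(y_t)\le24\sqrt\delta$, and~(b) and~\eqref{eq:sandwich} give
\[
  \frac{N(g_t)^2}L\le\ip{\nabla\hat\phi(y_t)}{g_t}
  \le\big(2\sqrt\delta+\tfrac32N(y_t)\big)N(g_t)\le38\sqrt\delta\,N(g_t).
\]
So $N(x_{t+1})\le62\sqrt\delta\le1/50$. On $\mathcal E_t$ the function $\hat\phi$
is convex, with curvature at most $L/2$. Therefore, for every
$w\in\mathcal E_t$,
\begin{equation}\label{eq:step}
  \hat\phi(x_{t+1})-\hat\phi(w)\le
  \frac L2\big(\norm{y_t-w}^2-\norm{x_{t+1}-w}^2\big)-\frac{\norm{g_t}^2}{4L}.
\end{equation}
Taking $w=x_t$ gives $\hat\phi(x_{t+1})+\frac L2\norm{u_t}^2\le0$, and
then~\eqref{eq:sublevel} completes the induction. In particular
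$x_{k+1}\in\mathcal E_t$ for every $t$.

\paragraph{The final gradient}
Let $a_0=1$, $\alpha_t=a_t/\theta_t$ and $a_{t+1}=a_t+\alpha_t$. The definitions
of $\theta_t$ and $\beta_t$ give, for $0\le t<k$,
\[
  \beta_{t+1}\alpha_{t+1}=\alpha_t,\qquad a_{t+2}\beta_{t+1}^2=a_t-\alpha_t,
  \qquad\text{and}\qquad a_k=\alpha_k .
\]
Put $e_t=\hat\phi(x_t)-\hat\phi(x_{k+1})$ and $r_t=x_{k+1}-x_{t+1}$. Add $a_t$
times~\eqref{eq:step} at $w=x_t$ to $\alpha_t$ times~\eqref{eq:step} at
$w=x_{k+1}$. The result is
\begin{align*}
  a_{t+1}e_{t+1}-a_te_t\le{}&
  \frac L2\big[a_{t+1}\beta_t^2\norm{u_{t-1}}^2-(a_t-\alpha_t)\norm{u_t}^2\big]\\
  &+L\big[\alpha_t\ip{u_t}{r_t}-\alpha_t\beta_t\ip{u_{t-1}}{r_{t-1}}\big]
  -\frac{a_{t+1}}{4L}\norm{g_t}^2 .
\end{align*}
Summed over $t=0,\dots,k$, both brackets telescope to zero, since $u_{-1}=0$ and
$r_k=0$. As $e_{k+1}=0$ and $e_0\le\delta$, we get
$\norm{g_k}^2\le4L\delta/a_{k+1}$.

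Finally, $\theta_{k-j}\ge1+j/2$ and
$1+1/\theta_{t+1}=(\theta_t^2/\theta_{t+1}^2)(1-\theta_t^{-2})$. Hence
\[
  a_{k+1}\ge\prod_{t=1}^k\Big(1+\frac1{\theta_t}\Big)
  \ge\theta_0^2\prod_{j\ge3}\Big(1-\frac4{j^2}\Big)=\frac{\theta_0^2}6
  \ge\frac L{24}.
\]
So $\norm{g_k}\le10\sqrt\delta$. Since $\norm{y_k}\le24\sqrt\delta$, we conclude
that $\norm{\nabla\phi(y_k)}\le\norm{g_k}+2\norm{y_k}\le58\sqrt\delta\le1/100$.
\qed

\end{document}
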